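\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\qz}{\mathbb Q_p/\mathbb Z_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\rN}{\mathrm N}
\newcommand{\rS}{\mathrm S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
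\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}

\begin{document}
\title{Prismatic $F$-gauges and arithmetic duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Artin--Verdier duality at a prime $p$ for every regular scheme that is separated and of finite type over $\Z$, with coefficients in an arbitrary perfect prismatic $F$-gauge. Neither properness nor any condition on the reduction is assumed. We prove the analogous statements over $\Z_p$ and for complete regular local rings with finite residue field. Among local complete intersections, the duality holds only for schemes that are regular along the fibre at $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number, and let $V$ be a connected regular scheme of dimension $d$, separated and of finite type over $\Z[1/p]$. For every locally constant constructible $\Z/p^r$-sheaf $L$ on $V$, Artin--Verdier duality and absolute purity give a perfect pairing of finite groups (cf.\ \cite{GS})
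\[
H^q(V,L)\times H^{2d+1-q}_c(V,L^\vee\otimes\mu_{p^r}^{\otimes d})\longrightarrow \Z/p^r .
\]
Sato \cite[Theorem 1.2.2]{S1} carried this pairing across the fibres of characteristic $p$. His theorem concerns regular schemes that are proper and flat over a ring of integers and semistable above $p$. Its coefficients are the $p$-adic \'etale Tate twists $\mathfrak T_r(n)$ with $0\le n\le d$.

In this paper we prove the duality at $p$ in the generality of the classical statement. The scheme is only required to be regular, and local systems are replaced by arbitrary perfect $F$-gauges. We also show that regularity is necessary, at least among local complete intersections.

\subsection{Arithmetic duality}
For a scheme $X$ put $V=X[1/p]$ and $Y=X\setminus V$. Let $\wh X$ be the $p$-adic completion and $\wh X_\eta$ its generic fibre. By an \emph{$F$-gauge on $\wh X$} we mean a perfect complex on the syntomification of $\wh X$, in the sense of Drinfeld and Bhatt--Lurie (see \S\ref{s:gauges}). Its \'etale realization is a lisse $\Z_p$-complex on $\wh X_\eta$. An \emph{$F$-gauge $E$ on $X$} consists of an $F$-gauge on $\wh X$, a lisse perfect $\Z_p$-complex $L$ on $V$, and an isomorphism of the \'etale realization with $L|_{\wh X_\eta}$. Its cohomology is
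\begin{equation}\label{glue}
R\Gamma(X,E)=R\Gamma(\wh X,E)\times_{R\Gamma(\wh X_\eta,L)}R\Gamma(V,L).
\end{equation}
There are duals $E^\vee$ and twists $E\{n\}$. The $F$-gauge $\cO\{n\}/p^r$ gives the syntomic complex $\Z/p^r(n)$ of \cite[\S8.4]{BL}, which is $\mathfrak T_r(n)$ in Sato's setting \cite{BM}. We write $H^q(X,E\otimes\qz)$ for the cohomology of $R\Gamma(X,E)\otimes\qz$. Cohomology with compact support is defined in \S\ref{s:compact}.

\begin{thm}\label{main}
Let $X$ be a connected regular scheme of dimension $d$, separated and of finite type over $\Z$. There is a trace map
\[
\tr_X:H_c^{2d+1}(X,\qz(d))\longrightarrow\qz,
\]
extending that of $V$, with the following property. For every $F$-gauge $E$ on $X$ and every $q\in\Z$, the pairing
\[
H^q(X,E\otimes\qz)\times H^{2d+1-q}_c(X,E^\vee\{d\})\longrightarrow\qz
\]
identifies the second group with the Pontryagin dual of the first.

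In particular, if $E$ is killed by a power of $p$ and $E^D:=E^\vee\{d\}[1]$, then
\begin{equation}\label{torsion}
H_c^{2d+1-q}(X,E^D)\simeq\Hom(H^q(X,E),\qz).
\end{equation}
The groups in \eqref{torsion} are finite if $Y$ is proper over $\Fp$.
\end{thm}

We have $\Z/p^r(n)^D=\Z/p^r(d-n)$, so Sato's theorem is the case of Tate twists on a proper semistable $X$. For Tate twists on a non-proper scheme the theorem can be stated without $F$-gauges.

\begin{cor}\label{modulus}
Let $X$ be as in Theorem \ref{main}. Let $\ol X$ be any integral compactification of $X$ over $\Z$, possibly singular, and let $D_m$ be the $m$-th infinitesimal neighbourhood of $\ol X\setminus X$. For all $q,n\in\Z$ and $r\geq 1$,
\[
\Hom(H^q(X,\Z/p^r(n)),\qz)\simeq\varprojlim_m H_c^{2d+1-q}(\ol X,D_m;\Z/p^r(d-n)).
\]
The groups on the right are relative syntomic cohomology groups, modified at the real place, and they are finite.
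\end{cor}

\subsection{Local duality}
Define $R\Gamma_Y(X,E)$ as the fibre of $R\Gamma(\wh X,E)\to R\Gamma(\wh X_\eta,L)$. It depends only on the $F$-gauge on $\wh X$.

\begin{thm}\label{local}
\textup{(1)} Let $X$ be a connected regular scheme of dimension $d$, separated and of finite type over $\Z_p$, with $Y\ne\emptyset$. There is a trace map such that, for every $F$-gauge $E$ on $\wh X$,
\[
H_c^{2d+1-q}(\wh X,E^\vee\{d\})\simeq\Hom(H^q_Y(X,E\otimes\qz),\qz).
\]
\textup{(2)} Let $X$ be the spectrum of a complete regular local ring of dimension $d$ with finite residue field of characteristic $p$, and let $x$ be its closed point. There is a trace map such that, for every $F$-gauge $E$ on $X$,
\[
H^{2d+1-q}(X,E^\vee\{d\})\simeq\Hom(H^q_x(X,E\otimes\qz),\qz).
\]
\end{thm}

\subsection{Necessity of regularity}
The definitions above make sense for local complete intersections, and in this class Theorem \ref{main} is optimal.

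\begin{thm}\label{converse}
Let $X$ be a local complete intersection of pure dimension $d$, separated and of finite type over $\Z$. Suppose that the two sides of \eqref{torsion} are abstractly isomorphic for all $q$ and all $E$ killed by a power of $p$. Then $X$ is regular at every point of $Y$.
\end{thm}

\subsection{Comparison with known results}
For Tate twists, the local theory of semistable families is also in \cite{S1}, and log smooth reduction is considered in \cite[\S2]{S2}. Yamamoto \cite{Y} studies a version with modulus on semistable families, in weights at most $p-2$. In characteristic $p$, a duality of the shape of Corollary \ref{modulus} is due to Jannsen--Saito--Zhao \cite{JSZ} when $\ol X$ is smooth and the boundary has simple normal crossings. Constructible \'etale sheaves, which correspond to weight zero, are treated in \cite{Mos} and \cite{JSS}. Bhatt--Mathew \cite{BM} describe $\Z/p^r(n)$ on all regular schemes flat over $\Z$.

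Duality for arbitrary $F$-gauges was proved by Bhatt and Lurie over $\Fp$ and over $\Z_p$ \cite[Chapters 4 and 6]{Bh}. For Poincar\'e duality along smooth proper morphisms see \cite{T}. Lazda \cite{La} proves local duality over $\mathbb F_q[[t]]$ and its fraction field for a $\mathcal D$-module version of $F$-gauges. Theorem \ref{local} covers ramified $p$-adic integer rings and arbitrary regular models in all dimensions. Its coefficients include finite locally free commutative group schemes of $p$-power order, by \cite{MM}.

Several ideas in the proof come from elsewhere. Reducing modulo the class $v_1$ and then gluing is the strategy of Bhatt and Lurie for $\Z_p$; Sato's induction on the weight \cite[\S10.4]{S1} is an earlier form of the first step. Proposition \ref{frob} is a graded counterpart of Greenlees' theorem that $\THH(R;k)$ is Gorenstein for a regular local ring $R$ \cite{Gr}, and is likewise proved by Gorenstein ascent. Lemma \ref{basic}\,(2) is the weight filtration of Guo--Li \cite{GL}. Our compact supports are modelled on those of Deligne \cite{D}. The proof of Theorem \ref{converse} adapts the argument of \cite{BM} that $F$-smoothness implies regularity; see also \cite{IS} for regularity criteria involving the $p$-th Nygaard graded piece.

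\subsection{Guide for the readers}
After the preliminaries of \S\ref{s:prelim}, we show in \S\ref{s:algebra} that the Nygaard graded algebra of a regular scheme, taken modulo $p$ and a class $\theta$, is finite and self-dual. We also prove that the Nygaard filtration is complete for arbitrary coefficients. In \S\ref{s:trace} we construct the trace maps, and we use a Cartier operator to show that they induce this self-duality. The duality theorems follow in \S\ref{s:duality} from coherent duality by gluing twice. Theorem \ref{converse} is proved in \S\ref{s:converse}.

\subsection{Notation and conventions}
Tensor products, limits and exterior powers are derived, and $M/s$ denotes the cone of $s$. We put $M^*=R\Hom(M,\Q/\Z)$. A pairing of complexes $A\otimes B\to C$ is \emph{perfect} with respect to $\tau:H^n(C)\to\Q/\Z$ if $H^{n-q}(B)\to H^q(A)^*$ is bijective for all $q$. The order of $A$ and $B$ matters. We write $j:V\to X$ for the inclusion and $L_R$ for $L_{R/\Z}$.

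An auxiliary grading is called the \emph{weight}. Let $\Lambda$ be a non-negatively graded $E_\infty$-ring with weight zero part $\Fp$, and let $M$ be a graded module with weights bounded below. Then $M\to M\otimes_\Lambda\Fp$ is an isomorphism in the lowest weight. Hence $-\otimes_\Lambda\Fp$ is conservative on such modules, and $M$ is perfect if $M\otimes_\Lambda\Fp$ is finite-dimensional. We refer to this as \emph{graded Nakayama}.

\section{Preliminaries}\label{s:prelim}

This section contains a gluing lemma, the facts on $F$-gauges that we use, and the definition of compact supports.

\subsection{Pairings of cartesian squares}
For a fibre product of complexes $A=A_1\times_{A_{12}}A_2$ put $A_i'=\fib(A_i\to A_{12})$. There are triangles $A_1'\to A\to A_2$ and $A_2'\to A\to A_1$.

\begin{lem}\label{square}
Let $A,B,C$ be three such fibre products, with a pairing of squares $A_\bullet\otimes B_\bullet\to C_\bullet$ and a map $\tau:H^n(C)\to\Q/\Z$. If $A_1'\otimes B_1\to C_1'\to C$ and $A_2\otimes B_2'\to C_2'\to C$ are perfect, then so is $A\otimes B\to C$.
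\end{lem}

\begin{proof}
Compare the long exact sequence of $B_2'\to B\to B_1$ with the dual of that of $A_1'\to A\to A_2$. Two of every three squares commute by naturality. For the third, let $a\in H^*(A_2)$ and $b\in H^*(B_1)$ have images $a_{12}$ and $b_{12}$. Up to sign, both $\partial a\cdot b$ and $a\cdot\partial b$ map in $H^*(C)$ to the Mayer--Vietoris boundary of $a_{12}b_{12}$. Now apply the five lemma.
\end{proof}

\subsection{Gauges and $F$-gauges}\label{s:gauges}
We follow \cite[\S\S5.5, 6.1, 6.3]{Bh} and \cite{GL}. Let $X$ be a separated noetherian local complete intersection. Then $\wh X$ is quasisyntomic, so it is covered by quasiregular semiperfectoid rings $S$. Each $S$ has a prism $(\Delta_S,I)$ with Nygaard filtration $N^{\ge i}\Delta_S$.

A \emph{crystal} on $\wh X$ is a family of perfect complexes over the rings $\Delta_S$, compatible with base change. A \emph{gauge} is such a family of perfect graded complexes over the Rees algebras $\bigoplus_{i\in\Z}N^{\ge i}\Delta_S$. Both notions satisfy quasisyntomic descent. The inclusions $N^{\geq i}\Delta_S\to\Delta_S$ and the Frobenius maps $N^{\ge i}\Delta_S\to I^i$ define two tensor functors $c^*$ and $\varphi^*$ from gauges to crystals. An \emph{$F$-gauge} is a gauge $E$ with an isomorphism $c^*E\simeq\varphi^*E$.

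Let $G\sh i$ be the shift of $G$ whose weight zero part is $G_i$, and let $t:\cO\sh1\to\cO$ be the Rees parameter. The $F$-gauge $\cO\{1\}$ is $\cO\sh1$ tensored with the Breuil--Kisin twist. One has $\cO\{1\}/t\simeq\cO\sh1/t$.

A \emph{test scheme} is a separated noetherian scheme $T$ with a regular morphism $T\to X$ such that $L_{T/X}/p=0$. For a crystal, a gauge or an $F$-gauge on $\wh X$, the complexes $R\Hom_{\wh T}(\cO,-)$ form a Zariski sheaf on test schemes. We denote it by $\Delta(-)$, $\rN(-)$ or $\rS(-)$, respectively. Thus $R\Gamma(\wh X,E)=\rS(E)(X)$, and
\begin{equation}\label{syn}
\rS(E)=\rN(E)\times_{\Delta(E)\oplus\Delta(E)}\Delta(E),
\end{equation}
where the two maps are $(c,\varphi)$ and the diagonal. The squares \eqref{glue} and \eqref{syn} are compatible with products.

Inverting $I$ and completing at $p$ turns $E$ into a Laurent $F$-crystal. These are equivalent to lisse complexes on $\wh X_\eta$ \cite[Corollary 3.7]{BS}, and this defines the \'etale realization $L$. We put $\rS_Y(E)(T)=\fib(\rS(E)(T)\to R\Gamma(\wh T_\eta,L))$.

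\emph{From here to the end of \S\ref{s:along}, crystals, gauges and $F$-gauges are taken over the derived reductions modulo $p$ of the above rings}, and $\cO$ denotes the corresponding unit.

For any ring $R$ let $\cN_R=\bigoplus_{i\ge0}(\mathrm{gr}^i_N\Delta_R)/p$ be the graded $E_\infty$-$R$-algebra of \cite[\S5.5]{BL}. It is left Kan extended from polynomial rings, and $\rN(\cO\sh i/t)=\cN^i$. We use the following published results.

\begin{enumerate}
\item[(P1)] \cite[\S2]{BM}. There is a morphism of $F$-gauges $v=v_1:\cO\{1-p\}\to\cO$ over $\Z_p$, which on crystals is isomorphic to $I\to\cO$. As a map of gauges it factors as $v=t\theta$, with $\theta:\cO\sh{-1}\{1-p\}\to\cO$. In particular $\varphi^*\theta$ is invertible. One has
\[
H^*(\cN_\Z)=\Fp[\theta,\alpha]/(\alpha^2),
\]
with $\theta,\alpha$ of weight $p$ and of degrees $0,1$. For every $R$, Frobenius induces $\cN_R[1/\theta]\simeq\bigoplus_{i\in\Z}\ol\Delta_R\{i\}/p$, where $\ol\Delta$ is Hodge--Tate cohomology.
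\item[(P2)] \cite[\S4]{BM}. If $R$ is regular, the Nygaard filtration on $\Delta_R\{n\}$ is complete for all $n$.
\item[(P3)] \cite[\S5]{AMMN}. The functor $R\mapsto\Fp(n)(\wh R)$ on all rings is left Kan extended from polynomial rings and has values in degrees $\le n+1$. It is naturally the fibre of a map between finite quotients of the Nygaard filtration, hence a finite extension of shifts of the $\cN^i_R$. For a henselian surjection $R\to R'$, the fibre of $\Fp(n)(\wh R)\to\Fp(n)(\wh{R'})$ lies in degrees $\le n$.
\end{enumerate}

The objects $\cO/t$, $\cO/\theta$, $\cO/v$ and
\[
K:=\cO/t\otimes\cO/\theta
\]
are structure sheaves of derived zero loci, hence commutative algebras. We have $K^\vee\simeq K\sh{p-1}[-2]$. Since $c^*K=\varphi^*K=0$, every perfect $K$-module is an $F$-gauge, and $\rS=\rN$ on it.

We extend $\Delta$, $\rN$ and $\rS$ to ind-objects by filtered colimits, and put
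\[
J_v=\varinjlim_m(\cO/v^m)^\vee=\fib(\cO\to\cO[1/v]),\qquad
J_0=\varinjlim_{a,b}(\cO/t^a\otimes\cO/\theta^b)^\vee .
\]
As $v=t\theta$, there is a triangle of ind-gauges
\begin{equation}\label{J}
J_0\longrightarrow J_v\longrightarrow J_v[1/t]\oplus J_v[1/\theta].
\end{equation}

\begin{lem}\label{basic}
Let $G$ be a gauge and $E$ an $F$-gauge on $\wh X$.
\begin{enumerate}
\item The map $c:\rN(G\sh{-a})\to\Delta(c^*G)$ is an isomorphism for $a\gg0$. Moreover $\rN(G)=\varprojlim\rN(G/v^m)$, and likewise for $\Delta$.
\item If $X$ is affine, then $G/t$ lies in the thick subcategory of $\cO/t$-modules generated by the $\cO\sh i/t$.
\item If $G'$ is an ind-gauge with $G'[1/v]=0$, then $\rN(G'[1/t])\simeq\Delta(c^*G')$ and $\rN(G'[1/\theta])\simeq\Delta(\varphi^*G')$.
\item There is an isomorphism $\rS_Y(E)\simeq\rS(E\otimes J_v)$, compatible with products.
\end{enumerate}
\end{lem}

\begin{proof}
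(1) On a quasiregular semiperfectoid cover $S$, the gauge $G$ is built from finitely many $\cO\sh i$. The first claim therefore holds over all quasiregular semiperfectoid $S$-algebras with one bound on $a$, and it descends. The second claim follows because perfect complexes over $\Delta_S/p$ are derived $I$-complete.

(2) Over each $S$, the base change of $G/t$ along $\cN_S\to\cN^0_S=S/p$ is a finite sum of perfect complexes $W_i$ of weight $i$. By flat descent the $W_i$ come from perfect complexes over $\cO_X/p$. If $a$ is the lowest weight that occurs, then $G/t$ vanishes in weights $<a$ and equals $W_a$ in weight $a$. The cone of $W_a\otimes_{\cO_X/p}\cO\sh{-a}/t\to G/t$ has only the $W_i$ with $i>a$. We conclude by induction, since each $W_i$ lies in the thick subcategory generated by $\cO_X/p$.

(3) The first isomorphism follows from (1). For the second we may replace $G'$ by $G'[1/\theta]$, and so assume $G'[1/t]=0$. Then $G'$ is built by colimits from objects of the form $G/t$. By (2) we are reduced to $\cO\sh i/t$, which is (P1).

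(4) By (1), $\rN(E[1/v])=\Delta(E)[1/I]$. Hence $\rS(E[1/v])$ is the fibre of $\varphi-1$ on $\Delta(E)[1/I]$, which is the cohomology of the \'etale realization. Here inverting $I$ commutes with descent because the complexes involved are uniformly bounded below.
\end{proof}

\subsection{Compact supports}\label{s:compact}
Let $A$ be a noetherian ring, $\fa$ an ideal, and $\wt A$ the $\fa$-adic completion. We recall two facts.

First, if $A/pA$ is $F$-finite, then $A/pA\to\wt A/p\wt A$ is flat and relatively perfect. Therefore $L_{\wt A/A}/p=0$.

Second, for torsion \'etale sheaves, cohomology with support in $V(\fa)$ is the same over $A$ and $\wt A$ (Fujiwara--Gabber, see \cite[\S6]{arc}), and cohomology is the same over $\wt A$ and $A/\fa$ \cite{Ga}. Thus, for a torsion sheaf $\cF$ on $U=\Spec A\setminus V(\fa)$ with extension by zero $\cF_!$,
\begin{equation}\label{FG}
\fib\big(R\Gamma(U,\cF)\to R\Gamma(U_{\wt A},\cF)\big)\simeq R\Gamma(\Spec A,\cF_!).
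\end{equation}
Taking $\fa=(p)$ shows that, for torsion coefficients, the fibre of $R\Gamma(T,E)\to R\Gamma(\wh T,E)$ is $R\Gamma(T,j_!L)$.

Now let $X$ be separated and of finite type over $\Z$ or $\Z_p$. Choose a compactification $\kappa:X\to\ol X$ over the base, integral if $X$ is. Choose also an ideal $\fa$ defining the boundary and a finite affine open covering of $\ol X$. Let $\Spec A$ run over the intersections of members of the covering, and put $X_A=X\times_{\ol X}\Spec A$. Both $X_A$ and $X_{\wt A}$ are test schemes. For a presheaf of complexes $F$ put
\[
\Gamma_!(X,F)=\varprojlim_A\ \fib\big(F(X_A)\to F(X_{\wt A})\big).
\]
This is a finite limit, so it commutes with limits and colimits in $F$.

Over $\Z_p$ put $\Gamma_c=\Gamma_!$. Over $\Z$, let $\Gamma_c(F)$ be the fibre of the map from $\Gamma_!(X,F)$ to the Tate cohomology of $\mathrm{Gal}(\C/\mathbb R)$ acting on $\Gamma_!(X_\C,F)$. This changes nothing for presheaves that vanish on $\C$-schemes. We define $R\Gamma_c(X,E)$ and $R\Gamma_c(\wh X,E)$, for integral as well as torsion coefficients, by applying $\Gamma_c$ to $T\mapsto R\Gamma(T,E)$ and to $\rS(E)$. For regular $X$ the duality theorems show that the result is independent of the choices.

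A pairing $F\otimes F'\to F''$ induces $F(X)\otimes\Gamma_cF'\to\Gamma_cF''$. For a closed point $x\in Y$ there is a natural map $\Gamma_xF\to\Gamma_cF$ from sections with support in $x$, because the images of the $X_{\wt A}$ miss $x$. By \eqref{FG}, $\Gamma_!(X,\cF)=R\Gamma(\ol X,\kappa_!\cF)$ for a torsion \'etale sheaf $\cF$. So on such sheaves $\Gamma_c$ is the usual compactly supported cohomology of Artin--Verdier duality.

\subsection{Setting, and coherent duality}\label{s:setting}
Until the end of \S\ref{s:duality}, $X$ is as in Theorem \ref{main} or \ref{local}, and $Y\ne\emptyset$. (If $Y=\emptyset$, Theorem \ref{main} is the classical duality.) Then $X$ is either flat over $\Z$ or of characteristic $p$. Every closed point of $Y$ has codimension $d$ and finite residue field. We put
\[
(\Gamma^+,\Gamma^-,\Gamma^\circ)=
\begin{cases}
(\Gamma,\Gamma_c,\Gamma_c)&\text{in the finite type cases},\\
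(\Gamma_x,\Gamma,\Gamma_x)&\text{in the complete local case},
\end{cases}
\]
where $\Gamma F=F(X)$. In the finite type cases let $\omega$ be the line bundle such that $\omega[d-1]$ is the relative dualizing complex over the base. In the local case let $\omega=\cO_X$.

\begin{lem}\label{coh}
For perfect complexes $\cG$ on $X$ supported on $Y$, a morphism $\lambda:\cG\to\omega[d-n]$ defines, functorially in $\cG$, a map $H^n(\Gamma^\circ\cG)\to\Q/\Z$. Let $\cF\otimes\cF'\to\cG$ be a pairing of such complexes whose composite with $\lambda$ makes $\cF$ and $\cF'$ dual. Then $\Gamma^+\cF\otimes\Gamma^-\cF'\to\Gamma^\circ\cG$ is perfect.
\end{lem}

\begin{proof}
In the local case this is Grothendieck's local duality. In the other cases extend $\cG$ to a bounded complex $\ol\cG$ of coherent $p$-power torsion sheaves on $\ol X$. The fibre of $A\to\wt A$ has no cohomology with support in $V(\fa)$. Hence
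\[
\Gamma_c\cG=\varprojlim_A\fib\big(\ol\cG(A)\to\ol\cG(A)\otimes_A\wt A\big)=\varprojlim_mR\Gamma(\ol X,\fa^m\ol\cG).
\]
The cohomology groups of the terms on the right are finite. By Grothendieck duality on $\ol X$ and Deligne's formula $\varinjlim R\Hom(\fa^m\ol\cG,-)=R\Hom_X(\cG,-)$ \cite{D}, the limit is $R\Hom_X(\cG,\omega[d])^*$. This identification is functorial in $\cG$, which gives both claims.
\end{proof}

\section{The Nygaard graded algebra of a regular scheme}\label{s:algebra}

This section contains the two consequences of regularity on which the duality rests, Propositions \ref{frob} and \ref{complete}.

\subsection{Comparison with the Hodge algebra}
Put $\cA_\Z=\bigoplus_i\rN(K\sh i)(\Spec\Z)$. By (P1) its cohomology is $\Fp[\alpha]/(\alpha^2)$. For any ring $R$ put
\[
\cA_R=\cN_R\otimes_{\cN_\Z}\cA_\Z,\qquad \cH_R=\bigoplus_{i\ge0}(\wedge^iL_R)/p\,[-i].
\]
Thus $\cA^i$ is the cone of $\theta:\cN^{i-p}\to\cN^i$, and $\rN(K\sh i)=\cA^i$. For quasiregular semiperfectoid $S$, the groups $\pi_{2i}$ of $\THH(S;\Z_p)$ and $\HH(S;\Z_p)$ are $\mathrm{gr}^i_N\Delta_S$ and the completion of $\wedge^iL_S[-i]$ \cite{BMS}. By descent and Kan extension, $\THH\to\HH$ gives a natural map of graded $E_\infty$-algebras $\cN_R\to\cH_R$.

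\begin{prop}\label{hodge}
\textup{(1)} For every ring $R$ this map induces $\cA_R\otimes_{\cA_\Z}\Fp\simeq\cH_R$. In particular there are natural triangles of $R$-modules
\begin{equation}\label{tri}
\cH_R^{i-p}[-1]\longrightarrow\cA^i_R\longrightarrow\cH^i_R .
\end{equation}
\textup{(2)} For $P=\Z[x_1,\dots,x_d]$, the map $\cA_P\to\cH_P$ has a section as a map of graded $E_\infty$-$P/p$-algebras, compatible with the augmentation $P\to\Z$, $x_i\mapsto0$.
\end{prop}

\begin{proof}
For a ring $S$ and a pointed commutative monoid $M$ there is a natural equivalence of $E_\infty$-rings
\[
\THH(S[M])\simeq\THH(S)\otimes_{\mathbb S}\THH(\mathbb S[M])\simeq\THH(S)\otimes_\Z\HH(\Z[M]).
\]
Let $S^\bullet$ be the completed \v Cech nerve of $\Z_p\to\Z_p[\mu_{p^\infty}]^\wedge$. Let $\Z[M^\bullet]$ be the \v Cech nerve of $P\to\Z[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$. The completion of $S^\bullet[M^\bullet]$ is the \v Cech nerve of a quasiregular semiperfectoid cover of $\wh P$. Homotopy groups modulo $p$ give an isomorphism of cosimplicial graded rings
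\[
\cN_{S^\bullet[M^\bullet]}\simeq\cN_{S^\bullet}\otimes_{\Fp}\cH_{\Z[M^\bullet]}.
\]
Totalizing, we obtain $\cN_P\simeq\cN_\Z\otimes_{\Fp}\cH_P$, compatibly with the maps to $\cH_P$ and with the augmentation. This proves (2), and it proves (1) for polynomial rings. The general case follows by Kan extension. The triangle comes from $\Fp\alpha\to\cA_\Z\to\Fp$.
\end{proof}

\subsection{Self-duality}
From now on put
\[
w=d+p-1 .
\]

\begin{prop}\label{frob}
Let $R$ be a regular local ring of dimension $d$ with finite residue field $k$ of characteristic $p$. Put $B=\cA_R\otimes_Rk$.
\begin{enumerate}
\item $H^a(B^i)$ is finite, and it vanishes unless $0\le i\le w$ and $-1\le a\le d$.
\item $H^a(B^w)=0$ for $a<d-1$, and $H^{d-1}(B^w)$ is a line over $k$. The products
\[
H^a(B^i)\times H^{d-1-a}(B^{w-i})\longrightarrow H^{d-1}(B^w)
\]
are non-degenerate.
\end{enumerate}
\end{prop}

\begin{proof}
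The Nygaard graded algebra of $k$ is $k[u]$, with $u$ of weight $1$. By (P1), $\theta$ is a non-zero multiple of $u^p$. So
\[
H^*(\cA_k)=k[u,\epsilon]/(u^p,\epsilon^2),
\]
where $\epsilon$, of weight $0$ and degree $-1$, comes from the derived reduction modulo $p$. Hence $\cA_k^*$ is a free $\cA_k$-module, generated by a functional on the part of weight $p-1$ and degree $-1$.

A regular system of parameters gives a map $P\to R$ with $R\otimes_P\Z=k$. The section of Proposition \ref{hodge}\,(2) gives a map of $\cA_\Z$-algebras
\[
\cA_R\otimes_{\cH_P}\Fp\longrightarrow\cA_k .
\]
After applying $-\otimes_{\cA_\Z}\Fp$ it becomes the K\"unneth isomorphism $\cH_R\otimes_{\cH_P}\cH_\Z\simeq\cH_k$. By graded Nakayama it is an isomorphism.

Put $\Lambda=\cH_P\otimes_P\Z$. Its cohomology is the exterior algebra over $\Fp$ on $dx_1,\dots,dx_d$, each of weight $1$ and degree $1$. We have shown that $B$ is a $\Lambda$-algebra with $B\otimes_\Lambda\Fp\simeq\cA_k$. Filtering $\Lambda$ by weight gives (1). Moreover $B$ is a perfect $\Lambda$-module, by graded Nakayama.

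The $\Lambda$-module $\Lambda^*$ is free, generated by a functional on the part of weight $d$ and degree $d$. Up to this shift, $B^*$ is therefore $R\Hom_\Lambda(B,\Lambda)$, and by perfectness $B^*\otimes_\Lambda\Fp$ is the $\cA_k$-module $\cA_k^*$. So $B^*\otimes_\Lambda\Fp$ is free of rank one over $\cA_k$. Its generator has the lowest weight, so it lifts to $B^*$. By graded Nakayama the lift freely generates $B^*$ over $B$. This generator is a functional on $H^{d-1}(B^w)$. Since $H^*(B^0)=k\oplus k\epsilon$, assertion (2) follows.
\end{proof}

\subsection{Finiteness and completeness with coefficients}
We return to the scheme $X$ of \S\ref{s:setting}.

\begin{lem}\label{finite}
Let $G$ be a gauge on $\wh X$. Then $\rN(G\otimes K)$ is the sheaf on test schemes defined by a perfect complex of $\cO_X$-modules supported on $Y$. Moreover $\rN(G\otimes K\sh i)=0$ for $|i|\gg0$, and $\rN(G\sh i/t)=0$ for $i\ll0$. Finally $\cA^i=0$ unless $0\le i\le w$.
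\end{lem}

\begin{proof}
The complex $L_X/p$ is perfect over $\cO_X/p$. Indeed, $X$ is either a local complete intersection of finite type or a hypersurface in the spectrum of a power series ring over $W(k)$. By \eqref{tri}, $\cA^i$ is perfect and commutes with pull-back to test schemes. Its vanishing follows from Proposition \ref{frob}\,(1) and Nakayama's lemma. The claims about $G$ follow from Lemma \ref{basic}\,(2).
\end{proof}

The next proof uses the Frobenius structure to reduce to constant coefficients.

\begin{prop}\label{complete}
For every $F$-gauge $E$ on $\wh X$ we have $\varprojlim_a\rN(E\sh a)=0$, the transition maps being $t$. Consequently $\rN((E/\theta)\sh a)=0$ as soon as $\rN(E\otimes K\sh i)=0$ for all $i\ge a$.
\end{prop}

\begin{proof}
Fix an affine test scheme $T$, which is regular. For a gauge $G$ on $\wh T$ put $Q(G)=\varprojlim_a\rN(G\sh a)(T)$. This exact functor inverts the maps $t$. Lemma \ref{basic}\,(1), applied to $G^\vee\otimes G'$, gives
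\[
R\Hom(c^*G,c^*G')=\varinjlim_aR\Hom(G\sh a,G').
\]
So $c^*$ identifies the localization of the category of gauges at the maps $t$ with a full subcategory of crystals. Hence $Q$ factors through an exact functor on the thick closure of the image of $c^*$.

Since $E$ is an $F$-gauge and $\varphi^*\theta$ is invertible,
\[
c^*(E/v)\simeq\varphi^*(E/v)\simeq\varphi^*(E/t).
\]
By Lemma \ref{basic}\,(2), this lies in the thick subcategory generated by the crystals $\varphi^*(\cO\{i\}/t)\simeq c^*(\cO\{i\}/v)$. These are killed by $Q$, by (P2). Therefore $Q(E/v)=0$, and the same holds for all twists of $E$. Lemma \ref{basic}\,(1) now gives $Q(E)=\varprojlim Q(E/v^m)=0$.

For the last claim, the tower $\rN((E/\theta)\sh i)$ is constant for $i\ge a$, and its limit is zero.
\end{proof}

\section{Trace maps}\label{s:trace}

We construct the trace maps and show that they induce the self-duality of Proposition \ref{frob} at every closed point of $Y$.

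\subsection{The Cartier operator}
The gauge $\cO/v$ is the fibre product of $\cO/t$ and $\cO/\theta$ over $K$. Let $q_t$ and $q_\theta$ denote the projections of these two gauges to $K$. For an $F$-gauge $E$, it follows from \eqref{syn} that $\rS(E/v)$ is the fibre of
\begin{equation}\label{four}
\begin{aligned}
\rN(E/t)\oplus\rN(E/\theta)&\longrightarrow\rN(E\otimes K)\oplus\Delta(E/v),\\
(a,b)&\longmapsto(q_ta-q_\theta b,\ \varphi a-cb).
\end{aligned}
\end{equation}
The map $K^\vee\to J_0\to J_v$ induces
\[
\gamma:\cA^w[-2]=\rS(K^\vee\{d\})\longrightarrow\rS(J_v\{d\})=\rS_Y(\cO\{d\}).
\]

\begin{lem}\label{cartier}
\textup{(1)} For every $F$-gauge $E$, the sheaf $\rS_Y(E)$ is a finite extension of shifts of the $\rN(E\otimes K\sh i)$.

\textup{(2)} There is a triangle
\[
\cA^w[-2]\xrightarrow{\,1-C\,}\cA^w[-2]\xrightarrow{\ \gamma\ }\rS_Y(\cO\{d\}).
\]
On cohomology, with or without supports, $C(a^pm)=aC(m)$ for local sections $a$ of $\cO_X$.
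\end{lem}

\begin{proof}
Suppose first that $\rN(E\otimes K\sh i)=0$ for all $i>0$. Then $q_\theta$ in \eqref{four} is an isomorphism by Proposition \ref{complete}. So is $\varphi$: by Lemma \ref{basic}\,(3), its cone has an exhaustive filtration with graded pieces $\rN(E\otimes K\sh{pb})$, $b\ge1$. Hence
\begin{equation}\label{C}
\rS(E/v)\simeq\fib\big(1-C:\rN(E\otimes K)\to\rN(E\otimes K)\big),\qquad C=q_t\varphi^{-1}c\,q_\theta^{-1}.
\end{equation}

For any $E$, the sheaf $\rS_Y(E)=\rS(E\otimes J_v)$ has an exhaustive filtration with graded pieces $\rS(E\{m(p-1)\}/v)[-1]$, $m\ge1$. These vanish for $m\gg0$ by \eqref{C} and Lemma \ref{finite}. Each of the four terms of \eqref{four} is a finite extension of the $\rN(E\otimes K\sh i)$, by Lemma \ref{finite}, Proposition \ref{complete} and Lemma \ref{basic}\,(1). This proves (1).

For $E=\cO\{d\}$ only the piece $m=1$ survives, and \eqref{C} for $\cO\{w\}$ gives the triangle. Its second arrow is induced by the connecting map $K[-1]\to\cO/v$. Up to a twist, a shift and a scalar in $\Fp^\times$, this map is dual to the projection $\cO/v\to K$. Indeed, both are pulled back from non-zero elements of the line $\Ext^1_{\Fp[t,\theta]}(\Fp,\Fp[t,\theta]/(t\theta))$. So we may take the second arrow to be $\gamma$.

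View $a$ as a section of $H^0\rN(\cO/t)$. The map $c:\rN(\cO/\theta)\to\Delta(\cO/v)$ is an isomorphism, since $\cA^i=0$ for $i<0$. Put $\tilde a=c^{-1}\varphi(a)$. We claim that $q_\theta(\tilde a)=a^p$. By naturality it is enough to check this over $\Z[a]$, and hence over a $p$-torsion free quasiregular semiperfectoid ring $S$. There $\varphi:S/p\to\Delta_S/(p,I)$ is induced by the $p$-th power map of $\Delta_S/p$, and $q_\theta$ is the projection to $S/p$. This proves the claim. The four maps in the definition of $C$ are compatible with products, so
\[
C(a^pm)=q_t\varphi^{-1}c(\tilde a\cdot q_\theta^{-1}m)=q_t\varphi^{-1}\big(\varphi(a)\cdot c\,q_\theta^{-1}m\big)=aC(m).\qedhere
\]
\end{proof}

\begin{lem}\label{socle}
Let $x\in Y$ be a closed point, and let $\tau_x:H^{2d+1}_x(X,\Fp(d))\to\Q/\Z$ be a non-zero homomorphism. Then $\tau_x\gamma$ is non-zero on the socle of the $\cO_{X,x}$-module $H_x^{2d-1}(\cA^w)$.
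\end{lem}

\begin{proof}
The group $M^i=H^i_x(\cA^w)^*$ is a finitely generated module over the completed local ring at $x$, with maximal ideal $\fm$. The transpose $\Phi$ of $C$ satisfies $\Phi(af)=a^p\Phi(f)$. Hence $1-\Phi$ is bijective on $\fm M^i$. Its kernel and cokernel on $M^i$ are therefore those on the finite group $M^i/\fm M^i$.

We claim that $1-C$ is injective on $H^{2d}_x(\cA^w)$. If $X$ is flat over $\Z$ this group is zero, because $\cA^w$ lies in degrees $\le d$ and $\dim Y=d-1$. If $X$ has characteristic $p$, then $H_x^{2d+2}(X,\Fp(d))=0$ by (P3), because $x$ is locally defined by $d$ equations. So $1-C$ is surjective on $H^{2d}_x(\cA^w)$, and hence injective by the first paragraph.

It follows that $\gamma:H^{2d-1}_x(\cA^w)\to H_x^{2d+1}(X,\Fp(d))$ is surjective. Thus $\tau_x\gamma$ is a non-zero element of $M^{2d-1}$ fixed by $\Phi$. It cannot lie in $\fm M^{2d-1}$, which is the annihilator of the socle.
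\end{proof}

\subsection{Passage to a compactification}\label{s:pass}
The complexes $\Z/p^r(n)$ and $\cA^i$ are defined on all schemes, in particular on $\ol X$. So is $\gamma$. Indeed, it factors through a natural map from $\cA^w_R[-2]$ to the fibre of $v:\Fp(d)(\wh R)\to\Fp(w)(\wh R)$, and this map extends to all rings by Kan extension.

\begin{lem}\label{excision}
Let $A$ be of finite type over $\Z$, $\Z_p$ or $\C$, and let $\fa$ be an ideal. Let $F$ be $\cA^i$, or $\Z/p^r(n)$, or the latter with supports in the locus $p=0$. Then cohomology of $F$ with support in $V(\fa)$ is the same over $A$ and $\wt A$. Moreover $\Z/p^r(n)(\wt A)=\varprojlim_m\Z/p^r(n)(A/\fa^m)$.
\end{lem}

\begin{proof}
By (P3) and \eqref{tri}, $\Z/p^r(n)$ is a finite extension of $R\Gamma(-,j_!\mu_{p^r}^{\otimes n})$ and of shifts of the $\cH^i$. For the \'etale term both claims were recalled in \S\ref{s:compact}. The first also holds for the \'etale cohomology of $A[1/p]$ and $\wt A[1/p]$, since these rings have the same $\fa$-adic completion.

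For $\cH^i$ the first claim follows from $\cH^i_{\wt A}=\cH^i_A\otimes_A\wt A$. For the second, recall that the cohomology groups of $\wedge^bL_{(A/\fa^m)/A}$ are pro-zero in $m$ for $b\geq 1$ (Andr\'e and Quillen; see \cite{Mor}). So $\varprojlim\cH^i_{A/\fa^m}=\varprojlim\cH^i_A\otimes_AA/\fa^m$. This equals $\cH^i_A\otimes_A\wt A$ because $\cH^i_A$ is pseudo-coherent.
\end{proof}

For these $F$ we conclude that
\begin{equation}\label{bar}
\Gamma_!(X,F)\simeq\varprojlim_A\fib(F(A)\to F(\wt A)).
\end{equation}
This gives maps $\Gamma_c(X,F)\to\Gamma_c(\ol X,F)$. They are compatible with $\gamma$ and with the maps from $\Gamma_xF$.

\subsection{Construction of the traces}

\begin{prop}\label{trace}
There are maps $\tau:H^{2d+1}\Gamma^\circ\rS_Y(\Z/p^r(d))\to\qz$, compatible as $r$ varies, with the following properties.
\begin{enumerate}
\item In the setting of Theorem \ref{main}, $\tau$ is induced by a map $\tr_X$ on $H_c^{2d+1}(X,\qz(d))$ that extends the trace of $V$.
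\item For $r=1$, the map $\tau$ is non-zero on $H_x^{2d+1}(X,\Fp(d))$ for every closed point $x\in Y$.
\item For $r=1$, the functional $\tau\gamma$ on $H^{2d-1}(\Gamma^\circ\cA^w)$ is defined by a morphism $\lambda:\cA^w\to\omega[1-d]$, as in Lemma \ref{coh}.
\end{enumerate}
\end{prop}

\begin{proof}
In the finite type cases we define the trace on $\ol X$ and compose with the map of \S\ref{s:pass}. Then $\tau\gamma$ factors through $H^{2d-1}(\ol X,\cA^w)$. A suitable truncation of $\cA^w_{\ol X}$ is a bounded coherent extension of $\cA^w_X$, so (3) follows from Grothendieck duality on $\ol X$. In the complete local case (3) holds for every functional, by local duality. It remains to construct the traces and to check (2).

\emph{Case 1: $X$ is of finite type and flat.} Let $y$ be a point of the fibre $\ol Y$ of $\ol X$ at $p$. Its residue field has a $p$-basis with at most $d-1$ elements, so $\Fp(d)=\Omega^d_{\log}[-d]$ vanishes on it. By (P3), the Nisnevich sheaf $U\mapsto\Fp(d)(\wh U)$ on $\ol Y$ has stalks in degrees $\le d$. The Nisnevich cohomological dimension of $\ol Y$ is at most $d-1$. Therefore the cohomology of this sheaf vanishes in degrees $\ge2d$. So in degree $2d+1$ we may replace $\Z/p^r(d)$ by $j_!\mu_{p^r}^{\otimes d}$, and we get
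\begin{align*}
H_c^{2d+1}(\ol X,\Z/p^r(d))&\simeq H_c^{2d+1}(\ol X[1/p],\mu_{p^r}^{\otimes d})&&\text{over }\Z,\\
H_{\ol Y}^{2d+1}(\ol X,\Z/p^r(d))&\simeq H^{2d}(\ol X[1/p],\mu_{p^r}^{\otimes d})&&\text{over }\Z_p .
\end{align*}
The second line also uses proper base change. On the right we have the usual trace. It is the \'etale trace of a flat morphism of relative dimension $d-1$, followed by the trace of class field theory.

To check (2), choose an integral closed curve in $X$ that passes through $x$ and is not contained in $Y$. Let $g:Z\to X$ be its normalization. The \'etale Gysin map $g_*j_!\mu_p[2-2d]\to j_!\mu_p^{\otimes d}$ is compatible with the traces. For $z\in Z$ above $x$, the group $H^3_z(Z,j_!\mu_p)$ is the $p$-torsion of the Brauer group of the henselian local field at $z$. The trace on it is the invariant map up to sign, which is non-zero.

\emph{Case 2: $X$ is of finite type and of characteristic $p$.} Let $\mathcal M_r$ be the complex of \'etale sheaves on $\ol X$ whose term of degree $a$ is $\bigoplus_{\operatorname{codim}y=a}i_{y*}W_r\Omega^{d-a}_{y,\log}$, with Kato's residue maps as differentials. There is a trace $H^{d+1}(\ol X,\mathcal M_r)\to\Z/p^r$ which restricts to the canonical isomorphism on $H_x^{d+1}(\mathcal M_r)=H^1(x,\Z/p^r)$ for each closed point $x$ (\cite{Mos}, \cite{JSS}).

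On a strictly henselian local $\Fp$-algebra, $\Z/p^r(d)$ lies in degrees $\le d$, and its $H^d$ is generated by symbols of units. For ind-smooth algebras this holds because $\Z/p^r(d)=W_r\Omega^d_{\log}[-d]$ \cite[\S8]{BMS}. In general, choose a henselian surjection from an ind-smooth algebra and apply (P3). Symbols of units have no residues, so restriction to the generic point defines a map $\Z/p^r(d)\to\mathcal M_r[-d]$ on $\ol X$. This gives the trace. On the smooth scheme $X$ the map is an isomorphism \cite{GrS}, which gives (2).

\emph{Case 3: $X=\Spec R$ is complete local.} In characteristic $p$, the ring $R$ is a completed local ring of $\mathbb P^d_k$, and we use Case 2 and Lemma \ref{excision}.

Suppose that $R$ is flat over $\Z_p$. The vanishing argument of Case 1 applies to cohomology with support in $x$. So we may again replace $\Z/p^r(d)$ by $j_!\mu_{p^r}^{\otimes d}$. Choose a finite flat map $f:X\to X_0=\Spec\Z_p[[x_1,\dots,x_{d-1}]]$. View $X_0$ as the spectrum of the completed local ring of $\mathbb P=\mathbb P^{d-1}_{\Z_p}$ at a closed point $x_0$. We define $\tau$ as the \'etale trace of $f$,
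\[
H_x^{2d+1}(X,j_!\mu_{p^r}^{\otimes d})\longrightarrow H^{2d+1}_{x_0}(X_0,j_!\mu_{p^r}^{\otimes d})=H^{2d+1}_{x_0}(\mathbb P,j_!\mu_{p^r}^{\otimes d}),
\]
followed by the trace of $\mathbb P$.

Choose a $\Q_p$-point $z_0$ of $X_0$ over which $f$ is \'etale, and a point $z$ above it. By purity, $H_z^{2d}(V,\mu_p^{\otimes d})$ is the $p$-torsion of the Brauer group of $z$. Consider the boundary map from this group to $H^{2d+1}_x(X,j_!\mu_p^{\otimes d})$, followed by $\tau$. Up to sign it is the corestriction to $z_0$ followed by the invariant map. It is therefore non-zero.
\end{proof}

\begin{cor}\label{sheafdual}
For every gauge $G$ on $\wh X$, the pairing
\[
\rN(G\otimes K)\otimes_{\cO_X}\rN(G^\vee\otimes K\sh w)\longrightarrow\cA^w\xrightarrow{\ \lambda\ }\omega[1-d]
\]
is a duality of perfect complexes.
\end{cor}

\begin{proof}
The claim is local. By Lemma \ref{basic}\,(2) it is enough to treat $\cA^i\otimes\cA^{w-i}\to\omega[1-d]$. We may check this after tensoring with the residue field $k$ of a closed point $x\in Y$. By Proposition \ref{frob}\,(2) we need only show that $\lambda\otimes k$ is non-zero on $H^{d-1}(B^w)$.

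By the same proposition, $\cA^w_x$ is represented by a complex of free modules in degrees $\ge d-1$. So $\Gamma_x\cA^w$ lies in degrees $\ge2d-1$, and the socle of $H_x^{2d-1}(\cA^w)$ is $\Ext^{2d-1}(k,\cA^w)$. Lemma \ref{socle} and Proposition \ref{trace} give a morphism $e:k\to\cA^w[2d-1]$ with $\lambda e\ne0$. Since $R\Hom(k,-)\simeq k\otimes(-)[-d]$, this is the required non-vanishing.
\end{proof}

\section{Duality for $F$-gauges}\label{s:duality}

In this section we prove Theorems \ref{main} and \ref{local}.

\subsection{Duality along the fibre at $p$}\label{s:along}

\begin{thm}\label{key}
For every $F$-gauge $E$ modulo $p$ on $\wh X$, the pairing
\[
\Gamma^+\rS_Y(E)\otimes\Gamma^-\rS(E^\vee\{d\})\longrightarrow\Gamma^\circ\rS_Y(\cO\{d\})
\]
is perfect with respect to $\tau$.
\end{thm}

\begin{proof}
We apply Lemma \ref{square} to the squares \eqref{syn} for $E\otimes J_v$, $E^\vee\{d\}$ and $J_v\{d\}$. By \eqref{J} and Lemma \ref{basic}\,(3), the fibre of $(c,\varphi)$ on $\rN(E\otimes J_v)$ is $\rN(E\otimes J_0)$. The fibre of the diagonal is $\Delta[-1]$. So we must show that the following two pairings are perfect, the first for $G=E$:
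\begin{align}
\Gamma^+\rN(G\otimes J_0)\otimes\Gamma^-\rN(G^\vee\{d\})&\longrightarrow\Gamma^\circ\rN(J_0\{d\}),\label{pN}\\
\Gamma^+\Delta(E\otimes J_v)\otimes\Gamma^-\Delta(E^\vee\{d\})&\longrightarrow\Gamma^\circ\Delta(J_v\{d\}).\label{pD}
\end{align}
The functional for \eqref{pN} is the restriction $\sigma$ of $\tau$. Up to sign, the functional for \eqref{pD} is $\sigma\partial$, in degree $2d$. Here $\partial:J_v[1/t][-1]\to J_0$ is a component of the connecting map of \eqref{J}, and we identify $\rN(J_v[1/t]\{d\})$ with $\Delta(J_v\{d\})$.

\emph{Step 1: \eqref{pN} is perfect for $G=G_0\otimes K^\vee$, where $G_0$ is any gauge.} In this case $G\otimes J_0=G$. The evaluation map factors as $G\otimes G^\vee\to K^\vee\to J_0$, where the first arrow is $K$-bilinear. So the pairing factors through $\rN(K^\vee\{d\})=\cA^w[-2]$, and there $\sigma$ restricts to $\tau\gamma$. The claim follows from Corollary \ref{sheafdual} and Lemma \ref{coh}.

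\emph{Step 2: \eqref{pN} is perfect if $G$ is a finite extension of gauges $E'\sh i$, with each $E'$ an $F$-gauge.} Put $K_{a,b}=\cO/t^a\otimes\cO/\theta^b$. By Step 1 and d\'evissage, \eqref{pN} is perfect for $G\otimes K_{a,b}^\vee$. We have
\begin{align*}
\rN(G\otimes J_0)&=\varinjlim_{a,b}\rN(G\otimes K_{a,b}^\vee),\\
\rN(G^\vee\{d\})&=\varprojlim_a\varprojlim_b\rN(G^\vee\{d\}\otimes K_{a,b}).
\end{align*}
In the second line, the inner limit is $\rN(G^\vee\{d\}/t^a)$ by the vanishing in low weights in Lemma \ref{finite}. The outer limit is computed by Proposition \ref{complete}. Now $\Gamma^+$ and $\Gamma^-$ commute with these limits and colimits, and $(-)^*$ turns colimits into limits. The claim follows.

\emph{Step 3: \eqref{pD} is perfect.} We have $J_v=\varinjlim(\cO/v^m)^\vee$ and $\Delta(E^\vee\{d\})=\varprojlim\Delta(E^\vee\{d\}/v^m)$. By the same limit argument and d\'evissage, we may replace $E$ by an $F$-gauge of the form $E/v$.

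Put $G=(E/\theta)\sh a$ with $a\gg0$. Then $c^*G\simeq c^*(E/v)$, $G\otimes J_v=G$ and $G[1/\theta]=0$. Moreover $\rN(G)=0$ by Proposition \ref{complete}. So \eqref{J} and Lemma \ref{basic}\,(1) give isomorphisms
\[
\partial:\Delta(E/v)[-1]\xrightarrow{\ \sim\ }\rN(G\otimes J_0),\qquad
c:\rN(G^\vee\{d\})\xrightarrow{\ \sim\ }\Delta((E/v)^\vee\{d\}).
\]
The map $c$ is multiplicative, and $\partial$ is induced by a map of ind-gauges. Hence these isomorphisms identify \eqref{pD} for $E/v$ with \eqref{pN} for $G$. The latter is perfect by Step 2.
\end{proof}

\subsection{Proof of the main results}
We return to integral coefficients.

\begin{proof}[Proof of Theorems \ref{main} and \ref{local}]
The pairing in Theorem \ref{main} defines a map
\[
R\Gamma_c(X,E^\vee\{d\})[2d+1]\longrightarrow\big(R\Gamma(X,E)\otimes\qz\big)^*
\]
between derived $p$-complete complexes, and similarly in Theorem \ref{local}. It is enough to show that this map is an isomorphism modulo $p$. Its reduction is the duality map for the mod $p$ $F$-gauge $E/p$ and the trace with $r=1$. Thus Theorem \ref{local} follows from Theorem \ref{key}.

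For Theorem \ref{main} we apply Lemma \ref{square} to the squares \eqref{glue} modulo $p$, taking $\Gamma$ for $E$ and $\Gamma_c$ for $E^\vee\{d\}$ and $\cO\{d\}$. The first pairing in that lemma is the one in Theorem \ref{key}. By \eqref{FG} and Proposition \ref{trace}\,(1), the second is
\[
R\Gamma(V,L/p)\otimes R\Gamma_c(V,(L/p)^\vee\otimes\mu_p^{\otimes d})\longrightarrow R\Gamma_c(V,\mu_p^{\otimes d})
\]
with its usual trace. It is perfect by the classical duality recalled in the introduction. This proves the duality. For torsion $E$ we have $E\otimes\qz=E[1]$, which gives \eqref{torsion}.

If $Y$ is proper, the groups $H^q_Y(X,E/p)$ are finite by Lemmas \ref{cartier}\,(1) and \ref{finite}. The groups $H^q(V,L/p)$ are also finite. The finiteness assertion follows, since a torsion $E$ is a direct summand of $E/p^r$ for large $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{modulus}]
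Put $F=\Z/p^r(d-n)$. By \eqref{bar} and Lemma \ref{excision},
\[
\Gamma_!(X,F)=\varprojlim_m\fib\big(F(\ol X)\to F(D_m)\big).
\]
The corresponding tower over $\C$ is constant, so the formula persists after the modification at the real place. As in the proof of Lemma \ref{excision}, $F$ is a finite extension of $j_!\mu_{p^r}^{\otimes d-n}$ and of pseudo-coherent complexes with cohomology killed by $p$. So its cohomology groups on the proper schemes $\ol X$ and $D_m$ are finite, and there is no $\varprojlim^1$ term. Now apply \eqref{torsion}.
\end{proof}

\subsection{A consequence in the local case}
The following extends \cite[Corollary 10.6.1]{S1} to arbitrary regular models and arbitrary coefficients.

\begin{cor}
Let $X$ be as in Theorem \ref{local}\,\textup{(1)}, proper and flat over $\Z_p$. Let $E$ be an $F$-gauge on $X$ killed by a power of $p$, with \'etale part $L$. The images of
\[
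H^q(X,E)\to H^q(V,L)\quad\text{and}\quad H^{2d-q}(X,E^D)\to H^{2d-q}(V,L^D)
\]
are exact annihilators under the duality of Tate and Poincar\'e on $V$.
\end{cor}

\begin{proof}
By proper base change $R\Gamma(X,j_!L^D)=0$, so $R\Gamma(X,E^D)=R\Gamma(\wh X,E^D)$. A class $a\in H^q(V,L)$ lies in the first image if and only if its boundary $\partial a\in H_Y^{q+1}(X,E)$ vanishes. By Theorem \ref{local}, this means that $\tau(\partial a\cup b)=0$ for all $b\in H^{2d-q}(X,E^D)$. By the construction of $\tau$, we have $\tau(\partial a\cup b)=\pm\tr_V(a\cup b|_V)$.
\end{proof}

\section{Duality implies regularity}\label{s:converse}

\subsection{Proof of Theorem \ref{converse}}
It is enough to show that $R=\cO_{X,x}$ is regular for a closed point $x\in Y$. Let $k$ be its residue field, and let $R_0$ be its quotient by a system of parameters. Since $R$ is Cohen--Macaulay, $R_0$ is a perfect complex on $X$ with dual $R_0[-d]$.

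The gauge $E=R_0\otimes_{\cO_X}K\sh p$ is killed by $c^*$ and $\varphi^*$. So it is a torsion $F$-gauge on $X$ with \'etale part zero, and
\[
E^D\simeq R_0\otimes_{\cO_X}K\sh{d-1}[-d-2].
\]
Therefore
\[
R\Gamma(X,E)=R_0\otimes_R\cA^p_R,\qquad R\Gamma_c(X,E^D)=R_0\otimes_R\cA_R^{d-1}[-d-2].
\]
By \eqref{tri}, $\cA_R^{d-1}$ lies in degrees $\le d-1$. So $H^i_c(X,E^D)=0$ for $i>2d+1$, and the hypothesis shows that $R_0\otimes_R\cA_R^p$ lies in degrees $\ge0$. This complex is perfect over the artinian local ring $R_0$. The first differential of its minimal free model kills the socle, so that model lies in degrees $\geq0$. Hence
\begin{equation}\label{van}
H^{-1}(k\otimes_R\cA^p_R)=0 .
\end{equation}

Suppose that $R$ is not regular. Then $H^{-2}(L_{k/R})\ne0$ \cite{An}, whereas $H^{-2}(L_k)=0$. So there is a non-zero map $k[1]\to k\otimes_RL_R$ whose composite to $L_k$ is zero. It is a split injection, as $k$ is a field. Apply $\wedge^p(-)[-p]$, which sends $k[1]$ to $k$, and reduce modulo $p$. We obtain a split injection $k/p\to k\otimes_R\cH^p_R$ whose composite to $\cH_k^p$ is zero.

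Since $H^{-1}(k/p)=k$, this gives a non-zero class in $H^{-1}(k\otimes_R\cH_R^p)$ that dies in $\cH^p_k$. By the naturality of \eqref{tri}, the connecting map $k\otimes_R\cH^p_R\to k\otimes_R\cH^0_R=\cH_k^0$ factors through $\cH^p_k$. So the class lifts to $H^{-1}(k\otimes_R\cA_R^p)$. This contradicts \eqref{van}. \qed

\begin{thebibliography}{AMMN}

\bibitem[An]{An} M.~Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Springer, 1974.

\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, On the Beilinson fiber square, Duke Math.\ J. 171 (2022).

\bibitem[Bh]{Bh} B.~Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton, 2022.

\bibitem[BL]{BL} B.~Bhatt, J.~Lurie, Absolute prismatic cohomology, arXiv:2201.06120.

\bibitem[BM1]{arc} B.~Bhatt, A.~Mathew, The arc-topology, Duke Math.\ J. 170 (2021).

\bibitem[BM2]{BM} B.~Bhatt, A.~Mathew, Syntomic complexes and $p$-adic \'etale Tate twists, Forum Math.\ Pi 11 (2023); arXiv:2202.04818.

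\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, Topological Hochschild homology and integral $p$-adic Hodge theory, Publ.\ Math.\ IH\'ES 129 (2019).

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, Prismatic $F$-crystals and crystalline Galois representations, Camb.\ J.\ Math. 11 (2023).

\bibitem[D]{D} P.~Deligne, Cohomologie \`a support propre et construction du foncteur $f^!$, appendix to R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. 20, 1966.

\bibitem[Ga]{Ga} O.~Gabber, Affine analog of the proper base change theorem, Israel J.\ Math. 87 (1994).

\bibitem[GS]{GS} T.~Geisser, A.~Schmidt, Poitou--Tate duality for arithmetic schemes, Compos.\ Math. 154 (2018).

\bibitem[Gr]{Gr} J.~P.~C.~Greenlees, Ausoni--B\"okstedt duality for topological Hochschild homology, arXiv:1406.2162.

\bibitem[GrS]{GrS} M.~Gros, N.~Suwa, La conjecture de Gersten pour les faisceaux de Hodge--Witt logarithmique, Duke Math.\ J. 57 (1988).

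\bibitem[GL]{GL} H.~Guo, S.~Li, Frobenius height of prismatic cohomology with coefficients, arXiv:2309.06663.

\bibitem[IS]{IS} R.~Ishizuka, K.~Shimada, The Nygaard graded piece, the Frobenius--Witt cotangent complex and regularity criteria, arXiv:2611.22214.

\bibitem[JSS]{JSS} U.~Jannsen, S.~Saito, K.~Sato, \'Etale duality for constructible sheaves on arbitrary schemes, J.\ reine angew.\ Math. 688 (2014).

\bibitem[JSZ]{JSZ} U.~Jannsen, S.~Saito, Y.~Zhao, Duality for relative logarithmic de Rham--Witt sheaves and wildly ramified class field theory over finite fields, Compos.\ Math. 154 (2018).

\bibitem[La]{La} C.~Lazda, Local Tate duality for syntomic cohomology in positive characteristic, arXiv:2610.21622.

\bibitem[MM]{MM} K.~Madapusi, S.~Mondal, Perfect $F$-gauges and finite flat group schemes, arXiv:2509.01573.

\bibitem[Mor]{Mor} M.~Morrow, Pro unitality and pro excision in algebraic $K$-theory and cyclic homology, J.\ reine angew.\ Math. 736 (2018).

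\bibitem[Mos]{Mos} T.~Moser, A duality theorem for \'etale $p$-torsion sheaves on complete varieties over a finite field, Compos.\ Math. 117 (1999).

\bibitem[S1]{S1} K.~Sato, $p$-adic \'etale Tate twists and arithmetic duality (with an appendix by K.~Hagihara), Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er. 40 (2007); arXiv:math/0610426.

\bibitem[S2]{S2} K.~Sato, \'Etale cohomology of arithmetic schemes and zeta values of arithmetic surfaces, arXiv:2001.09845.

\bibitem[T]{T} L.~Tang, Syntomic cycle classes and prismatic Poincar\'e duality, arXiv:2210.14279.

\bibitem[Y]{Y} K.~Yamamoto, Duality for $p$-adic \'etale Tate twists with modulus, arXiv:2201.01934.

\end{thebibliography}
\end{document}
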